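\documentclass[11pt,letterpaper]{article}
\usepackage{amsmath,amssymb,amsthm,booktabs}
\usepackage[margin=1in]{geometry}

\newtheorem{definition}{Definition}
\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\nnz}{\mathbf{nnz}(A)}
\newcommand{\Ot}{\tilde O}
\newcommand{\spn}[1]{\langle #1\rangle}
\DeclareMathOperator{\rank}{rank}

\title{Totally unimodular linear programs can be solved\\ in almost-linear time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a randomized algorithm that solves every totally unimodular linear program exactly in $N^{1+o(1)}\log^2(2H)$ expected time. Here $N$ is the total number of rows, columns and nonzeros of the constraint matrix, and $H$ bounds the integer right hand side and objective. This extends the almost-linear bound for minimum cost flow to the whole class. No structural information is needed as input: a Seymour-type decomposition is computed from the nonzeros in $N\log^{O(1)}N$ time.
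\end{abstract}

\section{Introduction}

This paper concerns the linear program
\begin{equation}\label{lp}
\mathop{\rm minimize}_{x\in\R^{m_2}}\ c^\top x\qquad\text{subject to}\qquad Ax=b,\quad x\ge 0,
\end{equation}
where $A\in\R^{m_1\times m_2}$ is totally unimodular, i.e., all its subdeterminants lie in $\{0,\pm1\}$. The entries of $b$ and $c$ are integers of absolute value at most $H\ge1$. Let $N=m_1+m_2+\nnz$, where $\nnz$ counts the nonzeros. The best-known example is minimum cost flow, which can be solved in $N^{1+o(1)}\log^2(2H)$ time \cite{chen,brand23}.

For the class as a whole, the known bounds are much larger (Table~\ref{tab}). Hinder \cite{hinder} bounds the number of iterations of restarted primal-dual hybrid gradient (PDHG) by a polynomial in the dimensions and $H$. Cole, Hertrich, Tao and V\'egh \cite{cole} give a first-order method whose dependence on $H$ is polylogarithmic. The best bounds we know of come from interior point methods for general linear programs \cite{cls,brand21}. They are at least quadratic in $N$ for sparse matrices with $m_1=\Theta(m_2)$.

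\begin{table}[!t]
\centering
\begin{tabular}{lll}
\toprule
Method & Time bound & Bound if $m_1,m_2,\nnz=\Theta(N)$\\
\midrule
Restarted PDHG \cite{hinder} & $Hm_1^{2.5}\nnz^{1.5}$ & $HN^4$\\
Gradient method \cite{cole} & $m_1^2m_2^{1.5}\|A\|_1^2\,\nnz$ & at least $N^{4.5}$\\
Interior point \cite{brand21} & $m_1m_2+m_1^{2.5}$ & $N^{2.5}$\\
Interior point \cite{cls} & at least $m_2^{\omega}$ & at least $N^{\omega}$\\
Theorem~\ref{thm:main} & $N^{1+o(1)}$ & $N^{1+o(1)}$\\
\bottomrule
\end{tabular}
\caption{Bounds for solving \eqref{lp} to high accuracy, without logarithmic factors. The exponent of matrix multiplication is $\omega\ge2$.}\label{tab}
\end{table}

We show that every totally unimodular linear program can be solved exactly in $N^{1+o(1)}\log^2(2H)$ expected time (Theorem~\ref{thm:main}). Up to the $o(1)$, the exponent of $N$ is that of reading the input. The algorithm is not a first-order method. It calls a minimum cost flow algorithm as a black box, and we make no claim that it is practical.

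The starting point is Seymour's theorem \cite{seymour}, which builds every totally unimodular matrix from network matrices, their transposes and matrices of bounded size. It has been used before to obtain polynomial-time optimization algorithms, e.g., in \cite{truemper87,awz}. There are two obstacles to an almost-linear bound. First, the standard algorithm for finding the decomposition, due to Truemper \cite{truemper90}, takes $O((m_1+m_2)^3)$ time. We find it in nearly linear time with a local search, whose cost depends only on the number of nonzeros strictly inside the part being split off. Second, the parts interact through convex functions of two variables, along a tree that may be deep and have large degrees. We replace each such function by three functions of one variable, which fit into a flow problem. This loses a logarithmic factor in the rate of convergence, and we arrange to pay it on only $O(\log^{1/3}N)$ levels of recursion.

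Several ingredients are borrowed. Augmenting toward a random endpoint of a truncated search is the idea of Forster et al.\ \cite{forster} for edge and vertex cuts. We combine it with local complementation \cite{bouchet} and with the growth of a separation from a nonsingular submatrix, as in \cite{cunningham,truemper90}. The optimization step is a restricted Dantzig--Wolfe decomposition \cite{dw}. Our scaling follows the proximity arguments of \cite{cook,hs}, and our rounding uses random perturbation as in \cite{ds}.

\paragraph{Notation} Let $R$ and $C$ be the disjoint sets of row and column indices of $A$, let $E=R\cup C$ and let $n=|E|$. For $V\subseteq E$, let $A[V]$ be the submatrix with rows $R\cap V$ and columns $C\cap V$. Its \emph{space} is
\[
W[V]=\{x\in\R^V: x_{R\cap V}=A[V]\,x_{C\cap V}\}.
\]
Thus $W:=W[E]$ is the kernel of $(-I\ \ A)$. The columns of this matrix are $a_e$ for $e\in E$, and $\spn X$ is the span of those indexed by $X$. The \emph{matroid of $A$} is the matroid of these columns. Let $G$ be the bipartite graph on $E$ whose edges are the nonzeros of $A$, and let $K$ be its adjacency matrix over $\F_2$, with rows $K_u$. We assume $G$ is connected, since components can be treated separately. Time counts operations on words of $O(\log(NH))$ bits, $\Ot$ hides powers of $\log N$, and high probability means $1-N^{-\gamma}$ for any desired constant $\gamma$.

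\paragraph{Paper outline} Section~\ref{sec:back} collects standard tools. Section~\ref{sec:tri} describes how the two sides of a cut of rank two interact. Section~\ref{sec:dec} computes the decomposition, and Section~\ref{sec:opt} uses it to prove the main theorem.

\section{Background on totally unimodular matrices}\label{sec:back}

A \emph{circuit} of $W$ is a support-minimal nonzero vector of $W$ with entries in $\{0,\pm1\}$. A vector $g$ \emph{conforms} to $x$ if $g_ex_e>0$ whenever $g_e\ne0$. A linearly independent set of integer vectors is \emph{saturated} if every integer vector in its span is an integer combination of it. We use the following elementary facts (see \cite{schrijver} for background).
\begin{itemize}
\item[(F1)] Every support-minimal nonzero vector of $W$ is a multiple of a circuit. Every $x\in W$ is a positive combination of at most $n$ circuits conforming to it, with integer coefficients if $x$ is integer.
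\item[(F2)] An integer matrix $A$ is totally unimodular if and only if every linearly independent set of columns of $(-I\ \ A)$ is saturated.
\item[(F3)] $W^\perp$ is the space of $-A^\top$. Every coordinate projection of $W$ is the space of a totally unimodular matrix.
\item[(F4)] A shortest path between two vertices of $G$ yields a circuit that contains both of them and whose columns are exactly those on the path. To obtain it, sign these columns so that the inner rows of the path cancel.
\end{itemize}

A \emph{cut} is a partition $(X,Y)$ of $E$, and its \emph{rank} is $\lambda(X)=\rank K[X,Y]$. Submatrices of $A$ have the same rank over $\F_2$ and $\R$, so $\lambda(X)=\dim(\spn X\cap\spn Y)$. \emph{Markers} for the cut are sets $X_0\subseteq X$ and $Y_0\subseteq Y$ such that $K[X_0,Y_0]$ is nonsingular of order $\lambda(X)$. The rows in $X_0$ span the rows of $K[X,Y]$. Hence deleting $X\setminus X_0$ preserves the rank of every cut that does not divide $X$. Markers also let us glue solutions together.

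\begin{lemma}\label{lem:glue}
Let $(X,Y)$ be a cut of rank at most two with markers $X_0,Y_0$, and let $X'\subseteq X$, $Y'\subseteq Y$. Then $x\in W[X'\cup Y']$ if and only if there are $\xi,\eta$ with
\[
(\xi,\eta)\in W[X_0\cup Y_0],\qquad (x_{X'},\eta)\in W[X'\cup Y_0],\qquad (\xi,x_{Y'})\in W[X_0\cup Y'].
\]
The pair $(\xi,\eta)$ is unique, is integer if $x$ is, and has entries bounded by $4n\|x\|_\infty$.
\end{lemma}

\begin{proof}
The rows in $Y_0$ occur in the first two systems. Subtracting them gives
\[
A_{R\cap Y_0,\,C\cap X_0}\,\xi_{C\cap X_0}=A_{R\cap Y_0,\,C\cap X'}\,x_{C\cap X'}.
\]
The matrix on the left is unimodular, so this determines $\xi_{C\cap X_0}$. Since the marker rows span, the equation extends to all rows in $Y$. The rows $Y'$ of the third system therefore say the same as the rows $Y'$ of the system for $W[X'\cup Y']$. Argue symmetrically for $\eta_{C\cap Y_0}$ and $X'$. The first system determines the remaining entries, and the bounds follow from these formulas.
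\end{proof}

\begin{definition}
A \emph{decomposition} is a tree $T$ with an assignment of the elements of $E$ to its nodes. Each tree edge must induce a cut of rank one or two, and it carries markers for that cut. For a subtree $D$, the set $E_D$ consists of the elements assigned to $D$ and, for each edge leaving $D$, the marker of the far side.
\end{definition}

A connected graph is \emph{prime} if every cut with at least two vertices on each side has rank at least two. Cuts of rank one are handled by the split decomposition \cite{cunningham}. Its clique nodes do not arise here because $G$ is bipartite, and markers are found by two sweeps of its tree.

\begin{theorem}[Dahlhaus \cite{dahlhaus}; Charbit, de Montgolfier and Raffinot \cite{charbit}]\label{thm:split}
In $O(N)$ time one can compute a decomposition with $O(n)$ nodes in which every cut has rank one and every graph $G[E_t]$ is prime or a star. These graphs have total size $O(N)$.
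\end{theorem}

We need Seymour's theorem in the following form. It combines the existence of an $R_{12}$ minor with the fact that the $3$-separation of $R_{12}$ into two six-element sets, each of rank four, extends to the whole matroid. See also \cite[Section 11.3]{truemperbook}.

\begin{theorem}[Seymour \cite{seymour}]\label{thm:seymour}
A $3$-connected regular matroid is graphic, is cographic, is $R_{10}$, or has a $3$-separation in which both sides have rank at least four.
\end{theorem}

It is convenient to work with a self-dual class of problems. A \emph{cost} is a function $f(x)=\sum_ef_e(x_e)$, where each $f_e:\R\to\R\cup\{\infty\}$ is closed, convex and piecewise linear with integer slopes and breakpoints. Finite ends of the domain count as breakpoints. Unless stated otherwise, each $f_e$ has $O(1)$ pieces. The cost has \emph{type} $(U,L)$ if its breakpoints and slopes are bounded in absolute value by $U$ and $L$, respectively. Its conjugate $f^*$ then has type $(L,U)$. By linear programming duality, $f$ has a minimizer on $W$ exactly when $f^*$ has one on $W^\perp$. Moreover, $x\in W$ and $y\in W^\perp$ are both minimizers exactly when
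\begin{equation}\label{eq:cs}
x_e\in\partial f_e^*(y_e)\quad\text{for all }e.
\end{equation}
Call $f_e$ \emph{tame} if it is finite and tends to infinity in both directions, and call $f$ tame if all $f_e$ are.

\begin{lemma}\label{lem:tame}
Suppose $f$ has type $(U,L)$ and has a minimizer on $W$. Then it has an integer minimizer with $\|x\|_\infty\le nU$, and if $f$ is tame all minimizers are convex combinations of such points. Restrict each $f_e$ that is not tame to $[-nU,nU]$ and continue it outside its domain with slopes $\pm(nL+1)$. Every minimizer of the resulting tame cost minimizes $f$.
\end{lemma}

\begin{proof}
By \eqref{eq:cs}, the minimizers form the intersection of $W$ with a box whose finite bounds are breakpoints. Intersect this set with any orthant. By total unimodularity, the vertices are integer and bounded by $nU$. This proves the first claim. Likewise there is a dual minimizer with $\|y\|_\infty\le nL$. These bounded minimizers still satisfy \eqref{eq:cs} after the modification. As the new slopes exceed $|y_e|$ in absolute value, \eqref{eq:cs} confines every minimizer to the region where $f$ is unchanged.
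\end{proof}

Scaling reduces everything to polynomially bounded data.

\begin{lemma}\label{lem:scale}
If a cost of type $(H,H)$ has a minimizer on $W$, then an integer minimizer can be found from integer minimizers of $O(\log^2(2nH))$ costs of type $(n^{O(1)},n^{O(1)})$ on $W$ or $W^\perp$, with $O(n)$ further time for each.
\end{lemma}

\begin{proof}
Let $f$ and $\tilde f$ be tame with the same slopes, and let corresponding breakpoints differ by at most $\Delta$. Let $x$ minimize $f$, and let $\tilde x$ be a minimizer of $\tilde f$ nearest to $x$ in $\ell_1$. We claim $\|\tilde x-x\|_\infty\le n\Delta$. Otherwise, some circuit $g$ in the decomposition (F1) of $\tilde x-x$ has coefficient above $\Delta$. Comparing slopes in each coordinate, the directional derivatives satisfy $\tilde f'(\tilde x;-g)\le-f'(x;g)\le0$. So $\tilde x$ could be moved closer to $x$, a contradiction.

Now take a cost of type $(U,L)$ and make it tame. Let $f^j$ be obtained by truncating its breakpoints toward zero to multiples of $2^j$. If $2^j>nU$, the origin minimizes $f^j$. By the claim, a minimizer of $f^j$ lies within $n2^j$ of any minimizer of $f^{j+1}$. Restrict to this box, shift, and divide by $2^j$. This reduces the problem to $O(\log(2nU))$ problems of type $(n,nL+1)$.

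Apply this reduction to the given cost, and then to the conjugate of each resulting problem. From a dual minimizer $y$, recover a primal one by minimizing the indicator function of \eqref{eq:cs}, which has type $(n,1)$.
\end{proof}

Call a totally unimodular matrix \emph{basic} if its matroid is graphic, is cographic, or has at most $150$ elements.

\begin{lemma}\label{lem:basic}
On the space of a basic matrix, consider a feasible cost with bounded domain, any number of pieces and $\beta$-bit data. An integer minimizer can be found in expected time $s^{1+o(1)}\beta^{O(1)}$, where $s$ counts rows, columns, nonzeros and pieces.
\end{lemma}

\begin{proof}
Matrices of bounded size are handled by the ellipsoid method. Otherwise, almost-linear time graph realization \cite{bw} gives a digraph whose circulations form the space or its orthogonal complement. The arcs can be oriented consistently because a totally unimodular signing is unique up to negating rows and columns \cite{camion}. In the first case, use one arc for each piece and the deterministic minimum cost flow algorithm of \cite[Theorem 1.1]{brand23}, which takes $s^{1+o(1)}\beta^{O(1)}$ time. In the second case, minimize $f^*$ in this way, within the box given by Lemma~\ref{lem:tame}. Then \eqref{eq:cs} is a system of integer difference constraints, which the negative-weight shortest path algorithm of \cite{bnw} solves within the same bound.
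\end{proof}

\section{A three-direction description of cuts of rank two}\label{sec:tri}

Call a cut of rank two \emph{solid} if neither side can be partitioned into two sets $X_1,X_2$ with $\lambda(X_1),\lambda(X_2)\le1$. The next lemma is a signed version of the familiar triangle in a $3$-sum. We prove it directly, since we need it for real vectors and for many cuts at once. For a cut of rank one we put $\Delta_X=\Delta_Y=\{\pm1\}$, and then (i) and (iii) are trivial.

\begin{lemma}\label{lem:tri}
Consider a decomposition whose cuts of rank two are solid. Each side $X$ of such a cut $(X,Y)$ has a sign $\sigma_X$ such that the following hold, where $\Delta_X=\{\pm(1,0),\pm(0,1),\pm(1,\sigma_X)\}\subset\R^{X_0}$.
\begin{itemize}
\item[(i)] $W[X_0\cup Y_0]$ is the graph of a linear bijection that maps $\Delta_X$ onto $\Delta_Y$.
\item[(ii)] Let $D$ be a subtree. For each far-side marker $X_0=\{x_1,x_2\}$ of $D$, append to $A[E_D]$ the column $a_{x_1}+\sigma_Xa_{x_2}$, restricted to the rows in $E_D$. The resulting matrix $A_D^+$ is totally unimodular.
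\item[(iii)] On each such marker, every circuit of $W[E_D]$ restricts to a vector in $\Delta_X\cup\{0\}$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $P=\spn X\cap\spn Y$ and $r(g)=\sum_{e\in X}g_ea_e$. The projection of $W$ onto $X$ is $W_X=r^{-1}(P)$. Let $\Sigma_X$ be the set of nonzero values of $r$ on circuits of $W_X$. If $g$ is such a circuit, minimality shows that its support $J$ is independent and $\spn J\cap P=\R\, r(g)$. We call $J$ a \emph{witness} for $r(g)$. By (F2), $r(g)$ is a primitive integer vector.

We first show that $\Sigma_X$ contains three pairwise nonparallel vectors. Write $W_X$ as the space of a totally unimodular matrix with graph $G'$. Give each column of that matrix the value of $r$ on its fundamental circuit. Suppose some component of $G'$ has two columns with independent values $r',r''$, and take a closest such pair. The other columns on a shortest path between them have value zero, so (F4) gives a circuit with value $\pm r'\pm r''$. If there is no such pair, the values in each component lie on a line. If two lines sufficed, grouping the components by line would partition $X$ into $X_1,X_2$ with
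\[
\lambda(X_i)=\dim\Big\{\sum_{e\in X_i}x_ea_e:x\in W\Big\}\le1,
\]
contrary to solidity. So there are three directions in either case.

Take determinants with respect to a basis of the lattice $P\cap\Z^R$. If $r\in\Sigma_X$ and $s\in\Sigma_Y$ are not parallel, the union of their witnesses is independent and hence saturated, so $|\det(r,s)|=1$. Suppose two nonparallel $r,r'\in\Sigma_X$ were congruent modulo two. Then every $s\in\Sigma_Y$ would satisfy $|\det(r,s)|=|\det(r',s)|=1$, which leaves only two directions for $s$. Thus $\Sigma_X$, and likewise $\Sigma_Y$, has exactly one pair $\pm r$ in each of the three nonzero classes modulo two. Congruent vectors have even determinant. It follows that $\Sigma_X=\Sigma_Y$ and that any two nonparallel members form a lattice basis.

Next we relate $\Sigma_X$ to the markers. Let $R'=(R\cap X)\setminus X_0$. On $\spn Y$, the coordinates in $R'$ are integer combinations of those in $R\cap X_0$. In particular, no nonzero vector of $W_X$ is supported in $R'$. In $A[X_0\cup Y]$ the set $X_0$ has cut rank $|X_0|$. So for each $x\in X_0$ there is $r_x\in\spn Y$ that agrees with $a_x$ outside $R'$. Then $r_x=r(g)$ for some $g$ supported in $\{x\}\cup R'$ with $g_x=1$, and this $g$ must be a circuit. Hence $r_{x_1},r_{x_2}$ are independent members of $\Sigma_X$, and we define $\sigma_X$ by $r_{x_1}+\sigma_Xr_{x_2}\in\Sigma_X$. A vector of $P$ that vanishes on the marker rows is zero. Therefore $(\xi,\eta)\in W[X_0\cup Y_0]$ if and only if $\sum\xi_xr_x+\sum\eta_yr_y=0$, which proves (i).

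For (ii), let $X^1,X^2,\dots$ be the far sides of $D$. For a side of rank one, the previous paragraph gives $\Sigma_{X^i}=\{\pm r_x\}$. Let $I$ be an independent set drawn from the sets $\Sigma_{X^i}$ and the columns assigned to $D$. If $I$ uses one member of $\Sigma_{X^i}$, replace it by a witness. If it uses two, replace them by a maximal independent subset of $X^i$. In any linear dependence on the new set, the contribution of $X^i$ lies in $\spn{X^i}\cap\spn{E\setminus X^i}$, and so in the span of the replaced vectors. The new set is therefore independent, and it is saturated by (F2). Each replaced group is itself saturated, so $I$ is saturated. On the span of all these vectors, the rows outside $E_D$ are integer combinations of marker rows. Deleting those rows thus preserves independence and saturation. It yields the columns of $(-I\ \ A_D^+)$ up to sign, so (F2) gives (ii).

Finally, suppose a circuit equals $(1,-\sigma_X)$ on $X_0$. Add to it the relation $(1,\sigma_X,-1)$ among $x_1$, $x_2$ and the appended column. The result is support-minimal and has entries $2$ and $-1$, contradicting (ii) and (F1).
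\end{proof}

\section{A decomposition algorithm that runs in nearly linear time}\label{sec:dec}

We refine each prime node of Theorem~\ref{thm:split}. A \emph{piece} is a set $V\subseteq E$ partitioned into \emph{atoms}, each of which is a \emph{single} vertex or a \emph{pair} of \emph{mates}. Within a piece, $G$, $K$ and $\lambda$ refer to $A[V]$. A \emph{separation} is a union of atoms $Z$ with $\lambda(Z)\le2$ and $|Z|,|V\setminus Z|\ge3$. Initially, a prime node is a piece consisting of singles. \emph{Splitting} at $Z$ creates two pieces joined by a tree edge. Each consists of one side and of a new pair, the marker of the other side.

Every union of atoms stands for a cut of the prime node with the same rank. Therefore
\begin{equation}\label{eq:prime}
\lambda(Z)\ge\min\{2,|Z|,|V\setminus Z|\}\quad\text{for every union of atoms $Z$.}
\end{equation}
Each new cut of $E$ has rank two and is solid. Indeed, each side contains three vertices of the prime node, so in any partition of that side one part contains two of them and has $\lambda\ge2$.

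A piece is \emph{finished} if $|V|\le100$, or if every separation has a side consisting of three singles.

\begin{lemma}\label{lem:finished}
If node $t$ is a finished piece, then $A_t^+$ is basic.
\end{lemma}

\begin{proof}
Assume $|V|>100$. In $(-I\ \ A_t^+)$ each pair has become a triangle, i.e., three columns any two of which span the third. Let $(U,U')$ partition the columns so that $P=\spn U\cap\spn{U'}$ has dimension at most two. Move each triangle to the side that holds at least two of its columns. This gives a partition $(Z,Z')$ into unions of atoms with $\spn Z\subseteq\spn U$ and $\spn{Z'}\subseteq\spn{U'}$. Thus $\spn Z\cap\spn{Z'}\subseteq P$, and all columns of $U\setminus Z$ lie in $P$. Consequently
\[
\dim\spn U\le\dim P+\dim\spn Z-\lambda(Z).
\]
As the piece is finished, we may assume that $Z$ comes from at most two vertices or from three singles. By \eqref{eq:prime}, in the first case $\dim\spn U\le\dim P$. In the second case $\dim P=2$ and $\dim\spn U\le3$. Hence the simplification of the matroid is $3$-connected, and each of its $3$-separations has a side of rank at most three. It is not $R_{10}$, which has ten elements and no triangle, because no two singles are parallel. By Lemma~\ref{lem:tri}(ii) and Theorem~\ref{thm:seymour} it is graphic or cographic. Adding parallel elements preserves both properties.
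\end{proof}

Let $\mu(X)$ be the number of vertices plus edges of $G[X]$. We want to find a separation $X$ in time $\Ot(\mu(X))$, although many more edges may leave $X$. For this purpose, give each vertex a random label in $\F_2^{O(\log N)}$. Store the support of each row $K_u$ in a balanced search tree with subtree sums of labels. Given $O(\log N)$ vectors stored in this way, binary search over prefixes finds the first nonzero coordinate of their sum in $\Ot(1)$ time, with high probability. Correct answers do not depend on the labels, so a union bound covers adaptive use. We assume from now on that no error occurs.

During a search, a \emph{query} asks for an unvisited nonzero coordinate of such a sum. If the coordinate found is already visited, we erase it from the summands and try again. The erasures are undone when the search ends. Each query and each erasure costs $\Ot(1)$.

The next lemma is the main tool of this section. Its proof makes one implicit augmentation, which lowers the rank to one, and then sweeps along a second shortest path.

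\begin{lemma}\label{lem:local}
Let $|V|\ge12$. Given a nonempty union of atoms $S$ and a positive integer $\nu$, there is an $\Ot(\nu)$ time procedure that either fails or returns a union of atoms $Z\supseteq S$ with $\lambda(Z)\le2$. If $X\supseteq S$ is a separation with $\mu(X)\le\nu$ and $|V\setminus X|\ge|V|/3$, then with probability at least $1/16$ it returns some $Z\subseteq X$.
\end{lemma}

\begin{proof}
Entries between mates do not affect the rank of a union of atoms. We set them to one in each matrix that we search, and write $\hat K$ for $K$ modified in this way.

A \emph{truncated search} is a breadth-first search from $S$ in the digraph of a matrix, carried out by queries. It records each visited vertex. It also records each edge $uv$ of $G$ revealed by erasing $v$ from the row $K_u$ of a visited vertex $u$. Once $2\nu$ distinct items are recorded, it stops and outputs a random endpoint $t$ of a random item, a vertex being its own endpoint. At most $\nu$ items lie within $X$, so $t\notin X$ with probability at least $1/4$. If the search runs out earlier, it outputs a uniformly random visited vertex. In our two uses at most one vertex is then unvisited, so the same bound holds. We fail if $t\in S$.

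\emph{First search.} Run a truncated search in $\hat K$. If it runs out, it has visited all of $V$ by \eqref{eq:prime}. Let $p_0,\dots,p_\ell=t_1$ be a shortest path from $S$ to its output. Local complementation at a vertex with row $\alpha$ adds $\alpha\alpha^\top$ to the off-diagonal entries. On each cut this is a sequence of row or column operations, so ranks are preserved.

Perform local complementations at $p_1,\dots,p_{\ell-1}$ in order. Put $g_1=\hat K_{p_1}$, and for $j\ge2$ let $g_j$ be $\hat K_{p_j}$ plus the unit vector of $p_j$. The path is induced, so by induction the row used in step $i$ is $g_1+\dots+g_i$. Off the diagonal, the result is
\[
K'=\hat K+\sum_{j,j'=1}^{\ell-1}\big(\ell-\max\{j,j'\}\big)\,g_jg_{j'}^\top ,
\]
and $K'_{p_0t_1}=1$. Define $B_{uv}=K'_{uv}+K'_{ut_1}K'_{p_0v}$, and then set the entries between mates to one. On a cut separating $p_0$ from $t_1$, this is one step of Gaussian elimination. Hence
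\begin{equation}\label{eq:drop}
\rank B[Z,V\setminus Z]=\lambda(Z)-1\quad\text{for every union of atoms $Z\supseteq S$ with $t_1\notin Z$.}
\end{equation}

We represent $B$ implicitly. The vertices $p_1,\dots,p_{\ell-2}$ were scanned completely, so $g_1,\dots,g_{\ell-2}$ have $O(\nu)$ nonzeros in total. For each dyadic interval of indices, store the sum of these vectors over even $j$ and the sum over odd $j$. The vectors $g_{\ell-1}$ and $\hat K_{p_0}$ are stored rows plus $O(1)$ unit vectors. Since the path is shortest, each vertex lies in the support of at most three $g_j$. Therefore, apart from the entry at its mate, row $u$ of $B$ is the sum of $K_u$ and $O(\log N)$ auxiliary vectors. Each vertex lies in the support of $O(\log N)$ auxiliary vectors. The representation is built in $\Ot(\nu)$ time and supports queries and entry evaluations. It causes $O(\log N)$ additional erasures per visited vertex.

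\emph{Second search.} Run a truncated search in $B$, with output $t_2$. If it reaches $t_1$, stop and take $t_2=t_1$. If it runs out first, the visited set has $\lambda=1$ by \eqref{eq:drop}, so it is $V\setminus\{t_1\}$ by \eqref{eq:prime} provided $|S|\ge2$. (If $S$ is a single, we simply return $Z=S$ at the outset.) Let $d(v)$ be the distance from $S$ in $B$, and let $q_0,\dots,q_{\ell'}=t_2$ be a shortest path. The search determines $\min\{d(v),\ell'\}$ for every $v$.

\emph{Sweep.} Start with $Z=S$ and $i=0$. Each vertex that enters $Z$ is marked visited and put in a queue. To process a queued vertex $u$, repeatedly query for $v\notin Z$ with
\begin{equation}\label{eq:viol}
B_{uv}\ne B_{uq_{i+1}}B_{q_iv},
\end{equation}
until none remains. When such a $v$ is found, let $j=\min\{d(v),\ell'\}$ and act as follows.
\begin{itemize}
\item[(a)] If $j>i+1$ and $B_{uq_j}=1$, put $q_i$ back in the queue, set $i=j-1$, and add the atom of the new $q_i$ to $Z$.
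\item[(b)] Otherwise, add the atom of $v$ to $Z$.
\end{itemize}
When the queue is empty, each row of $B[Z,V\setminus Z]$ is a multiple of the row of some $q_{i'}$, where $i'$ is a present or former value of $i$. For a former value, $q_{i'}$ was processed again with $i>i'$. Then $B_{q_{i'}q_{i+1}}=0$, so its row is zero. Thus the rank is at most one. If $t_1\notin Z$, we return $Z$, and $\lambda(Z)\le2$ by \eqref{eq:drop}. Otherwise we fail.

With probability at least $1/16$ we have $t_1,t_2\notin X$. Assume this. By \eqref{eq:drop}, the arcs of $B$ leaving $X$ form a nonempty product $I\times O$. Let $i^*=\min_{u\in I}d(u)$. Every vertex of $O$ is at distance $i^*+1$. So the path leaves $X$ exactly once, with $q_{i^*}\in I$ and $q_{i^*+1}\in O$.

We claim that $Z\subseteq X$ and $i\le i^*$ throughout. Rule (a) preserves this because no arc goes from $X$ to $q_j$ for $j>i^*+1$. Now suppose that $v\notin X$ satisfies \eqref{eq:viol}. The product structure rules out $i=i^*$. So $i<i^*$, which gives $q_i\notin I$, $B_{q_iv}=0$ and $B_{uv}=1$. Then $u\in I$, $v\in O$ and $j=i^*+1$, and rule (a) applies. Hence rule (b) only adds atoms of $X$, proving the claim.

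In this event the sweep makes $O(|X|)$ queries and $\Ot(\mu(X))$ erasures. We can therefore stop it and fail after $\Ot(\nu)$ time.
\end{proof}

It remains to supply starting sets and to show that few searches suffice.

\begin{lemma}\label{lem:piece}
Consider a piece $V_0$ with $n_0>100$ vertices. In $\Ot(\mu(V_0))$ time it can be split so that, with high probability, every resulting piece is finished or has at most $0.9n_0$ vertices.
\end{lemma}

\begin{proof}
We repeatedly split off separations with at most $n_0/2$ vertices and continue with the other piece, the \emph{core}. We stop at once if the core has at most $0.9n_0$ vertices, and we assume below that this does not happen. Each vertex of $V_0$ is represented by an atom of the core, which we track by union--find. For a separation $X$ of the core, let $\hat X\subseteq V_0$ be the set it represents. Call $X$ \emph{light} if $|\hat X|\le n_0/2$. Every separation has a light side, and light separations satisfy the size condition of Lemma~\ref{lem:local}. A \emph{link} is an edge of the core between different atoms.

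To split at $Z$, first find $G[Z]$ by scanning all but the two vertices of largest degree in $Z$. With $Z$ marked visited, query the rows $K_u$, $u\in Z$, to find an edge $xy$ leaving $Z$. Then query the rows $K_u+K_{uy}K_x$ to complete the markers. This takes $\Ot(1)$ time per vertex and edge deleted from the core.

\emph{Starting sets.} Build the compressed binary trie of the rows of $K[V_0,V_0]$. For each vertex $u$, let $\Gamma(u)$ contain $u$, two neighbors of $u$ (one if it has only one), and the branching coordinate of each trie node at which $u$ lies in the smaller subtree. Ties are broken arbitrarily. Then $|\Gamma(u)|=O(\log N)$, and any two different rows $K_u,K_{u'}$ differ at a coordinate in $\Gamma(u)\cup\Gamma(u')$.

Let $\mathcal L$ list the triples $(u,v,w)$ in which $uv$ is an edge of $G[V_0]$ and $w\in\Gamma(u)\cup\Gamma(v)$. All this takes $\Ot(\mu(V_0))$ time. The \emph{seed} of a triple is the union of the atoms that currently represent $u$, $v$ and $w$. The triple is \emph{eligible} if $uv$ is still a link and the seed has at least three vertices.

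\emph{Trials.} A trial draws a uniformly random triple. It also draws $\nu=2^j$ with probability $2^{-j}$ for $1\le j\le\lceil\log_2\mu(V_0)\rceil$, and does nothing with the remaining probability. If the triple is eligible, we apply Lemma~\ref{lem:local} to its seed and split at the output $Z$ provided $|Z|\le n_0/2$. Apart from splitting, a trial takes $\Ot(1)$ expected time. We run eight epochs of $\Theta(|\mathcal L|\log N)$ trials each. By a Chernoff bound for the sum of the values $\nu$, this takes $\Ot(\mu(V_0))$ time with high probability.

Fix an epoch. A triple is \emph{live} if it was eligible when the epoch began, its edge is still a link, and its seed lies in a light separation. Live triples are eligible, and a triple that is not live never becomes live within the epoch. Let $X$ be a light separation. A link within $X$ is \emph{good} if it is the edge of a live triple with seed in $X$, and \emph{bad} otherwise. We claim that the bad links form a matching on vertices that were singles when the epoch began, and that the numbers $g$ and $b$ of good and bad links satisfy
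\begin{equation}\label{eq:good}
g\ge b(b-6)/4.
\end{equation}

To prove this, work in $G[V_0]$ and let $uv$ be bad. No triple $(u,v,w)$ with $w\in\hat X$ was eligible when the epoch began. So $u$ and $v$ were singles, and $\Gamma(u)\cup\Gamma(v)$ meets $\hat X$ only in $\{u,v\}$. By \eqref{eq:prime}, each of $u,v$ has a second neighbor, so each has a neighbor outside $\hat X$. One of them is a row and the other is a column. Hence both off-diagonal blocks of the cut $\hat X$ have rank one. All rows of $\hat X$ that have outside neighbors therefore have the same outside neighbors, and likewise for columns.

Suppose $uv$ and $u'v$ are both bad. The rows $K_u$ and $K_{u'}$ differ by \eqref{eq:prime}, but only inside $\hat X$. So $\Gamma(u)\cup\Gamma(u')$ contains a vertex of $\hat X$ adjacent to exactly one of $u,u'$. It is none of $u,u',v$, a contradiction. Thus the bad links form a matching.

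Next, no three bad links form an induced matching. Otherwise, take a row $y$ and a column $y'$ outside $\hat X$ that are adjacent to their three columns and three rows, respectively. Combining $y,y'$ with any subset $I$ of the three links gives a determinant $\pm(A_{yy'}+\sum_{i\in I}\epsilon_i)$, for fixed signs $\epsilon_i$. The expression in parentheses takes four different values, contradicting total unimodularity. By Mantel's theorem, at least $\binom b2-b^2/4$ pairs of bad links are joined by an edge. At most $b$ of these edges join mates, and the others are good links. This proves \eqref{eq:good}.

Let $\Phi$ count the live triples. For a live triple, choose a minimal light separation $X$ containing its seed. Regard $X$ as a graph of atoms and links. Any union of its components has $\lambda\le2$, so by minimality there are at most two components. Hence $\mu(X)=O(g+b+1)$. Since $g\ge1$, \eqref{eq:good} gives $g=\Omega(\mu(X))$. With probability $\Omega(1/(|\mathcal L|\mu(X)))$, a trial draws this triple, draws $\nu\ge\mu(X)$, and returns a subset of $X$. That subset is $X$ by minimality, and splitting it off destroys at least $g$ live triples. Summing over live triples, each trial decreases $\Phi$ by $\Omega(\Phi/|\mathcal L|)$ in expectation. With high probability, every epoch therefore ends with $\Phi=0$.

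Let $X$ be a light separation after the last epoch. Atoms only merge, so $\hat X$ was represented by a light separation at all earlier times. By \eqref{eq:good}, it had at most six links after the first epoch. Each split inside it removes a link, so some later epoch made no such split. Since that epoch ended with $\Phi=0$, no eligible triple had its seed in $X$, and $X$ has not changed since. By the claim, every component of $X$ is a single, a pair, or two adjacent singles. We call pairs and sets of two adjacent singles \emph{couples}.

\emph{Final pass.} For each couple $S$, the rows of $K[S,V\setminus S]$, extended by zeros, span a plane $P\subseteq\F_2^V$. The \emph{class} of $P$ consists of the couples with this plane and the at most three singles $v$ with $K_v\in P$. Its members are disjoint, because $P$ vanishes on each of its couples. Any union of members has $\lambda\le2$. Label sums identify all classes in $\Ot(\mu(V_0))$ time.

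Treat the classes in turn, ignoring members already touched in this pass. If a couple remains in the class, merge the other members into it one at a time. Each merge is a split at three or four vertices.

Suppose a light separation $X$ survives. If it had a couple as a component before this pass, then all its components belonged to one class. No other class could merge anything inside $X$, so they would have become a single atom, which is impossible. Hence $X$ consists of nonadjacent singles. Their rows are distinct nonzero vectors of a plane, so there are exactly three. The core is finished.
\end{proof}

\begin{theorem}\label{thm:dec}
In $\Ot(N)$ time, with high probability, one can compute a decomposition with $O(n)$ nodes in which every cut of rank two is solid and every $A_t^+$ is basic.
\end{theorem}

\begin{proof}
Apply Theorem~\ref{thm:split}. Star nodes are graphic. Apply Lemma~\ref{lem:piece} to each prime node, and then recursively to every piece that has shrunk by the factor $0.9$ and still has more than $100$ vertices. A split preserves $\sum(|V|-4)$ and leaves pieces with at least five vertices, so there are $O(n)$ splits. Each duplicates only the vertices and edges among its four marker vertices. Hence each of the $O(\log N)$ levels has total size $O(N)$. Lemma~\ref{lem:finished} completes the proof.
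\end{proof}

\section{Solving totally unimodular linear programs}\label{sec:opt}

Fix the decomposition of Theorem~\ref{thm:dec} and root it. Charge each nonzero of $A$ to the lowest common ancestor of the nodes holding its row and column. Let the weight $w(t)$ be $|E_t|$ plus the number of nonzeros charged to $t$, so that $w(T)=O(N)$. A nonzero of $A[E_D]$ is charged to $D$, or involves the marker above $D$, or lies within one marker. Thus $A[E_D]$ has size $O(w(D))$ and can be listed in $\Ot(w(D))$ time.

The next lemma reduces a problem on a subtree to problems on subtrees that are $k$ times lighter. Its essential feature is that the number of calls to each of them does not depend on $k$.

\begin{lemma}\label{lem:rec}
Let $2\le k\le N\le\bar H$. Every subtree $D$ contains disjoint subtrees $F$, each of weight at most $w(D)/k$, with the following property. Suppose a cost of type $(\bar H,\bar H)$ has a minimizer on $W[E_D]$. With probability $1-N^{-10}$, an integer minimizer can be found using
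\begin{itemize}
\item integer minimizers of $O(\log^3\bar H)$ tame costs of type $(\bar H^{O(1)},\bar H^{O(1)})$ on each $W[E_F]$, and
\item $w(D)N^{o(1)}(k\log\bar H)^{O(1)}$ further expected time.
\end{itemize}
\end{lemma}

\begin{proof}
\emph{Partition.} Repeatedly select a deepest node whose remaining subtree weighs more than $w(D)/k$, and detach that subtree. Close the selected set under lowest common ancestors. This gives between one and $2k$ \emph{special} nodes. The components $F$ left by deleting them from $D$ are the \emph{clusters}. Each weighs at most $w(D)/k$ and has one or two edges to special nodes. Call a cluster \emph{pendant} if it has one. Only $O(k)$ clusters are not pendant.

The special nodes and clusters are the \emph{parts}. The \emph{ports} of a part are its marker coordinates for edges to other parts. The other coordinates of the parts partition $E_D$. By Lemma~\ref{lem:glue}, vectors $\delta\in W[E_D]$ correspond to families of vectors in the spaces of the parts, subject to a \emph{gluing condition} $(\xi,\eta)\in W[X_0\cup Y_0]$ on each edge between parts. By the uniqueness in that lemma, all ports are bounded by $4n\|\delta\|_\infty$, and they are integer if $\delta$ is.

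For each cluster we need a set $\mathcal R_F$ containing the restriction to the ports of every circuit of $W[E_F]$. If $F$ is not pendant, take all of the at most $81$ vectors with entries in $\{0,\pm1\}$. If $F$ is pendant, take zero and the signed unit vectors. If it has two ports and they are connected in $G[E_F]$, also take both signs of the restriction of the circuit from (F4). If they are not connected, no circuit contains both. Lemma~\ref{lem:tri}(iii) shows that $\mathcal R_F$ has the required property, and that for pendant $F$ its nonzero members lie in the corresponding set $\Delta$.

\emph{Preparing the cost.} Make $f$ tame by Lemma~\ref{lem:tame}, and let $U$ bound its breakpoints. Choose independent uniform $z_e\in\{1,\dots,\bar z\}$ with $\bar z=2n^2UN^{10}$. Replace $f$ by $(2n^2U\bar z+1)f(x)+z^\top x$. This cost is tame, and its integer minimizers minimize the old cost. As a function of one $z_e$, the optimal value is concave and piecewise linear with integer slopes in $[-nU,nU]$. Two minimizers can differ in coordinate $e$ only if $z_e$ is one of its at most $2nU$ breakpoints. So with probability $1-N^{-10}$ there is a unique minimizer $x^\star$, and it is integer.

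The directional derivative at $x^\star$ along each circuit is then a positive integer. By (F1) and convexity,
\begin{equation}\label{eq:sharp}
f(x)-f(x^\star)\ge\|x-x^\star\|_\infty\qquad\text{for all }x\in W[E_D].
\end{equation}
Let $L=\bar H^{O(1)}$ bound the slopes. Finally, replace $f(x)$ by $\vartheta f(x/\vartheta)$, for an integer $\vartheta=\bar H^{O(1)}$ chosen below. This preserves the slopes and \eqref{eq:sharp}, and makes the entries of $x^\star$ multiples of $\vartheta$.

\emph{One iteration.} We maintain an integer $x\in W[E_D]$ with $f(x)\le f(0)$, starting from zero. Put $h(\delta)=f(x+\delta)-f(x)$. Write $h_t$ and $h_F$ for the sums of its terms over the non-port coordinates of a part. By \eqref{eq:sharp}, the vector $\delta^\star=x^\star-x$ and its ports are bounded by $M:=4n^3LU\vartheta$.

For each cluster $F$, each $r\in\mathcal R_F$ and each power of two $1\le\tau\le M$, compute an integer minimizer $\delta^{F,r,\tau}$ of $h_F$ over the vectors in $W[E_F]$ whose ports equal $\tau r$. To do so, give the ports indicator costs, make them tame by Lemma~\ref{lem:tame}, and make one recursive call. If the answer has the wrong ports, there is no such vector and we omit this index. Each cluster has at most $Q:=81\lceil1+\log_2M\rceil$ indices.

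The \emph{model} has variables $\delta^t\in W[E_t]$ for special nodes $t$, and $\theta_{F,r,\tau}\in[0,1]$. Cluster $F$ is given the vector $\sum_{r,\tau}\theta_{F,r,\tau}\delta^{F,r,\tau}$. We impose all gluing conditions. We also bound each coordinate of $\delta^t$ by $M$, except for the ports facing pendant clusters. The objective is
\begin{equation}\label{eq:model}
\sum_t h_t(\delta^t)+\sum_{F,r,\tau}\theta_{F,r,\tau}\,h_F(\delta^{F,r,\tau}).
\end{equation}

The optimal value of the model is at most $h(\delta^\star)$. To see this, use the pieces of $\delta^\star$ at the special nodes. In a cluster, use (F1) to write the piece of $\delta^\star$ as a sum of conforming circuits, with repetition. At most $M$ of them have any given restriction $r\ne0$. Divide these into groups whose sizes $\tau$ are distinct powers of two. Put all circuits with $r=0$ into one group, with $\tau=1$. The sum of a group has ports $\tau r$, so its value under $h_F$ is at least $h_F(\delta^{F,r,\tau})$. A convex function of one variable that vanishes at zero is superadditive on numbers of the same sign. Hence the values of the groups add up to at most $h_F(\delta^\star)$. Setting $\theta=1$ for the groups and $\theta=0$ otherwise reproduces the ports of $\delta^\star$, which proves the bound.

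Conversely, an optimal solution of the model glues to some $\delta\in W[E_D]$. In each cluster the weights $\theta/Q$ sum to at most one. By convexity, $h(\delta/Q)$ is at most $1/Q$ times \eqref{eq:model}, and so at most $h(\delta^\star)/Q$. Round the column coordinates of $x+\delta/Q$ to integers and recompute its row coordinates. The resulting integer vector $x^+\in W[E_D]$ satisfies
\[
f(x^+)-f(x^\star)\le\Big(1-\frac1Q\Big)\big(f(x)-f(x^\star)\big)+n^2L.
\]
We keep the better of $x$ and $x^+$. After $O(Q\log M)$ iterations the gap is at most $2Qn^2L$. Since $Q=O(\log(\vartheta\bar H))$, some $\vartheta=\bar H^{O(1)}$ makes this smaller than $\vartheta/2$. By \eqref{eq:sharp}, rounding to multiples of $\vartheta$ then gives $x^\star$. Each cluster is called $O(Q^2\log M)=O(\log^3\bar H)$ times.

\emph{Solving the model.} The gluing conditions that do not involve pendant clusters are $O(k)$ homogeneous linear equations. Drop them, and add any rational linear function of their residuals to a nonnegative multiple of \eqref{eq:model}. The problem then separates. The variables of a non-pendant cluster range over a box. What remains is one problem for each special node $t$ together with its pendant clusters.

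In that problem, substitute $s=\tau\theta\in[0,\tau]$. By Lemma~\ref{lem:tri}(i), the port of $t$ facing a pendant cluster becomes a sum of terms $s\,r'$ with $r'\in\Delta_X\cup\{0\}$. Variables with $r'=0$ are optimized separately. Collect the others into one variable for each of the at most three directions. Its cost is convex and piecewise linear with integer breakpoints, and is obtained by sorting the terms by slope. The columns of these variables are $a_{x_1}$, $a_{x_2}$ and, if that direction occurs, $a_{x_1}+\sigma_Xa_{x_2}$, all restricted to the rows in $E_t$. After clearing denominators in the slopes, we have a cost on the space of $A_t^+$, with unused appended columns deleted. This matrix is basic and has size $O(w(t))$. Lemma~\ref{lem:basic} solves the problem with $\delta^t$ and $s$ integer.

Let $\Pi\subseteq\R^{O(k)}$ consist of the pairs $(\rho,\zeta)$ such that some solution of the relaxed model has residual $\rho$ and objective at most $\zeta$. We have just given a linear optimization oracle for the polyhedron $\Pi$. By integrality, its vertices have $O(k\log\bar H)$ bits, and its only extreme ray increases $\zeta$. Optimization and separation over rational polyhedra are equivalent in deterministic oracle time polynomial in the dimension and the encoding length of the vertices and rays \cite[Theorem 6.4.9]{gls}. So $(k\log\bar H)^{O(1)}$ oracle calls suffice to minimize $\zeta$ over $\Pi\cap\{\rho=0\}$.

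The same oracle answers are valid for the polyhedron generated by the origin, the returned points and that ray. Hence it has the same optimum. A linear program of size $(k\log\bar H)^{O(1)}$ finds an optimal convex combination of these points. The same combination of the underlying solutions solves the model. The total time is as claimed.
\end{proof}

We can now prove the main theorem.

\begin{theorem}\label{thm:main}
Let $A$ be totally unimodular and given by a list of its nonzeros. Let $b$ and $c$ be integer vectors with entries bounded by $H$ in absolute value. There is a randomized algorithm that returns integer optimal solutions of \eqref{lp} and its dual, or correctly reports that \eqref{lp} is infeasible or unbounded, in expected time
\[
\big(m_1+m_2+\nnz\big)^{1+o(1)}\log^2(2H).
\]
The same holds with lower and upper bounds on the entries of $x$ and $Ax$ that are infinite or are integers bounded by $H$.
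\end{theorem}

\begin{proof}
First consider a cost of type $(N^{O(1)},N^{O(1)})$ that has a minimizer on $W$. Compute the decomposition of Theorem~\ref{thm:dec}, and apply Lemma~\ref{lem:rec} recursively with $k=2^{\lfloor(\log_2N)^{2/3}\rfloor}$. The recursion has depth $d=O(\log^{1/3}N)$. At every level, $\log\bar H\le2^{O(d)}\log N$. Hence each subtree in the recursion is called at most
\[
\big(2^{O(d)}\log N\big)^{3d}=2^{O(\log^{2/3}N)}
\]
times. The subtrees on one level are disjoint and have total weight $O(N)$. The total expected time is therefore $N^{1+o(1)}$, and by a union bound the failure probability is at most $N^{-8}$ for large $N$. By (F3), the same applies to $W^\perp$.

Solve the problem together with its conjugate and check feasibility and \eqref{eq:cs} in $O(N)$ time. Start again if the check fails or the time exceeds a constant multiple of its bound. The answer is then always correct, and the expected time remains $N^{1+o(1)}$. By Lemma~\ref{lem:scale}, a cost of type $(H,H)$ that has a minimizer can be minimized in expected time $N^{1+o(1)}\log^2(2H)$.

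To express \eqref{lp} in this form, give row $i$ the indicator function of $\{b_i\}$, and give column $j$ the function $c_jx_j$ with domain $[0,\infty)$. General bounds only change these domains. Minimizing $\sum_e\operatorname{dist}(x_e,\operatorname{dom}f_e)$ over $W$ decides primal feasibility. The same construction for $f^*$ on $W^\perp$ decides dual feasibility. If both are feasible, we minimize $f$ and $f^*$. For their integer minimizers $x$ and $y$, the vectors $x_C$ and $-y_R$ are optimal for \eqref{lp} and its dual.
\end{proof}

\end{document}
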